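\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RCA}{\mathsf{RCA}_0}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\HT}{\mathsf{HT}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Coding the double jump with bounded sums]{Coding the double jump with bounded sums and two or three colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dzhafarov, Jockusch, Solomon, and Westrick found a computable $3$-coloring of $\N$ such that every infinite set whose sums of at most three terms are monochromatic computes $0'$. We replace $0'$ by $0''$, with the same numbers of colors and terms. We then show that two colors suffice to code $0''$ with sums of at most four terms. In fact it is enough to use the sums of any three prescribed lengths greater than $1$. No apartness condition is imposed on the solutions. Finally, for all $a<b$ with $b\geq 3$, Hindman's Theorem for two colors and sums of exactly $a$ or $b$ terms implies $\ACA$ over $\RCA$.
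\end{abstract}

\maketitle

\section{Introduction}

Let $\N$ denote the positive integers. By Hindman's Theorem \cite{H}, abbreviated $\HT$, every finite coloring of $\N$ is constant on the nonempty finite sums of distinct elements of some infinite set. We ask how much information a computable coloring can code into such a set when both the colors and the lengths of the sums are few. For background on computability and reverse mathematics we refer to \cite{So} and \cite{Si}.

\begin{defn}
For $L,X\subseteq\N$, let $\FS^L(X)$ be the set of sums of $\ell$ distinct elements of $X$, where $\ell$ ranges over $L$. The principle $\HT^L_k$ says that every coloring $c:\N\to k$ is constant on $\FS^L(X)$ for some infinite $X$. We call $c$ an \emph{instance} and $X$ a \emph{solution}. When $L=\{1,\dots,n\}$ we write $\FS^{\leq n}$ and $\HT^{\leq n}_k$.
\end{defn}

\begin{defn}
A principle \emph{codes} a set $A$ if it has a computable instance all of whose solutions compute $A$.
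\end{defn}

Blass, Hirst, and Simpson \cite{BHS} proved that $\HT$ codes $0'$. Dzhafarov, Jockusch, Solomon, and Westrick \cite{DJSW} obtained the same conclusion for $\HT^{\leq 3}_3$, and Carlucci, Ko{\l}odziejczyk, Lepore, and Zdanowski \cite{CKLZ} obtained it for $\HT^{\leq 2}_4$. The latter authors also coded $0'$ with two colors, using sums of at most two or of exactly three terms, but only for solutions that are \emph{apart}. This means that the nonzero digits of each element all come before those of the next. Other restrictions on the lengths of the sums are studied in \cite{C} and \cite{CDHJSW}.

For the full theorem, Liao \cite{L} constructed a computable instance with no $\Pi^0_3$ solution, and Liu and Patey \cite{LP} proved that only arithmetical sets can be coded. The strongest coding result recorded in \cite{LP}, even for unbounded sums and any number of colors, is still that for $0'$.

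In Section \ref{three} we prove that $\HT^{\leq 3}_3$ codes $0''$. In Section \ref{two} we prove our main result: $\HT^L_2$ codes $0''$ whenever $L$ contains three numbers greater than $1$. In particular $\HT^{\leq 4}_2$ codes $0''$. Section \ref{pairs} treats two lengths $a<b$ with $b\geq 3$. There we show that two colors code $0'$ and yield $\ACA$, and that four colors code $0''$ if $a\geq 2$.

Coding by the parity of a number of gaps is an idea of \cite{BHS}, and our count is closest to the version in \cite{CKLZ}, where the first nonzero digit of a number determines how much of the coded set is consulted. As in \cite{DJSW}, we use the value of that digit to force solutions to spread out. In \cite{DJSW} and \cite{CKLZ} this step costs extra colors. To avoid that cost, we make the count nearly or exactly invariant under multiplication by the relevant lengths or their ratio. One bit can then do both jobs.

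We have not been able to determine whether $0''$ is the most that bounded sums can code with two colors. This and related questions are collected in the last section.

\section{Three colors and sums of length at most $3$}\label{three}

We begin with a coding lemma that will be used in each of the next sections as well. Fix a computable 1-1 function $f:\N\to\N$ with range $0'$, and put $K_n=\{f(j)\mid j\leq n\}$. For $m,n\geq 0$ define subsets of $\N$ by
\begin{align*}
C(m)&=\{j\mid f(j)<m \text{ or } (\exists e<m)[\Phi_e^{0'}(e)\text{ halts in exactly $j$ steps}]\},\\
C(m,n)&=\{j\leq n\mid f(j)<m \text{ or } (\exists e<m)[\Phi_e^{K_n}(e)\text{ halts in exactly $j$ steps}]\}.
\end{align*}
The finite set $C(m,n)$ can be computed from $m$ and $n$. The following two properties are clear, the second by the use principle.
\begin{enumerate}
\item[(P1)] Each of $C(m)$ and $C(m,n)$ has at most $2m$ elements.
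\item[(P2)] For all $m$ and $J$, the sets $C(m,n)$ and $C(m)$ agree on $[1,J]$ for all sufficiently large $n$.
\end{enumerate}

Fix a prime $q$, and number the positions in a base $q$ expansion starting from $0$. For $s\in\N$, let $\lambda(s)$ and $\mu(s)$ be the least and greatest positions at which $s$ has a nonzero digit, and let $i(s)$ be its digit at position $\lambda(s)$. A \emph{cell} of a finite set $C\subseteq\N$ is an interval $[j,j')$, where $j<j'$ are consecutive elements of $C$. We say that $s$ \emph{occupies} this cell if it has a nonzero digit at some position in the cell, that is, if $(s \bmod q^{j'})\geq q^j$. Let $N(s,C)$ be the number of cells of $C$ that $s$ occupies.

\begin{defn}
A coloring $c$ \emph{detects cells} if there is a computable function $d$ with nonnegative integer values such that $c(u+t)\neq c(u+w+t)$ whenever $u,w,t\in\N$, $m=\lambda(u)$, and some cell $[j,j')$ of $C(m,\mu(t))$ satisfies
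\begin{equation}\label{cell}
\mu(u)+d(m)<j\leq\lambda(w)\quad\text{and}\quad \mu(w)+d(m)<j'\leq\lambda(t).
\end{equation}
\end{defn}

Suppose that \eqref{cell} holds and $1\leq k\leq q^{d(m)}$. The nonzero digits of $ku$, $kw$, and $kt$ then lie below, inside, and above the cell, respectively. This gives the next property.
\begin{enumerate}
\item[(P3)] Under \eqref{cell}, the numbers $u+t$ and $u+w+t$ have the same values of $\lambda$, $i$, and $\mu$, namely $m$, $i(u)$, and $\mu(t)$. Moreover, for $C=C(m,\mu(t))$ and $1\leq k\leq q^{d(m)}$,
\[
N(k(u+w+t),C)=N(k(u+t),C)+1.
\]
\end{enumerate}
The set $C(m,\mu(t))$ may contain false elements no matter how large $t$ is. They do no harm in (P3), because the two sums being compared use the same set.

\begin{lem}\label{coding}
Let $2\leq a<b$, and let $c$ be a coloring that detects cells. If $\FS^{\{a,b\}}(X)$ is monochromatic and $\lambda$ is unbounded on $X$, then $0''\leq_T X$.
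\end{lem}

\begin{proof}
Let $U=\FS^{\{a-1\}}(X)$. This set is computable from $X$, and $\lambda$ is unbounded on it. For $u\in U$ put $p(u)=\mu(u)+d(\lambda(u))$.

We claim that, given $u\in U$ and an element $j>p(u)$ of $C(\lambda(u))$, we can compute from $X$ an upper bound for $C(\lambda(u))$. Let $m=\lambda(u)$ and $p_0=j$. For $r=0,\dots,2m$, find $b-a$ distinct elements $x\in X$ with $\lambda(x)>p_r$, let $w_r$ be their sum, and put $p_{r+1}=\mu(w_r)+d(m)$. Note that $p_r<\lambda(w_r)\leq p_{r+1}$. The bound will be $p_{2m+1}$.

Suppose instead that $C(m)$ has an element greater than $p_{2m+1}$. By (P1), one of the $2m+1$ disjoint intervals $(p_r,p_{r+1}]$ misses $C(m)$. For this $r$ there are consecutive elements $j_1<j_2$ of $C(m)$ with
\[
j\leq j_1\leq p_r<p_{r+1}<j_2.
\]
By (P2), we can choose $t\in X$ such that $\lambda(t)\geq j_2$ and $[j_1,j_2)$ is a cell of $C(m,\mu(t))$. Then $u$, $w_r$, $t$, and this cell satisfy \eqref{cell}, so $c(u+t)\neq c(u+w_r+t)$. Every summand of $w_r$ exceeds $u$, and $t$ exceeds $w_r$. Hence $u+t$ and $u+w_r+t$ are sums of $a$ and of $b$ distinct elements of $X$. This contradiction proves the claim.

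Now let $R(e,j)$ be any $X$-computable relation such that $R(e,j)$ and $e<m$ together imply $j\in C(m)$. We show that $A=\{e\mid(\exists j)R(e,j)\}$ is $X$-computable. Call $u\in U$ \emph{early} if $R(e,j)$ holds for some $e<\lambda(u)$ and $j>p(u)$.

Suppose first that $\lambda$ is unbounded on the early elements. Given $e_0$, search for an early $u$ with $\lambda(u)>e_0$, along with its witnesses $e$ and $j$. The claim gives a bound for $C(\lambda(u))$, and hence for any witness to $e_0\in A$. Suppose next that $\lambda(u)\leq m_0$ for all early $u$. Given $e_0$, find $u\in U$ with $\lambda(u)>\max\{e_0,m_0\}$. Then $p(u)$ bounds any witness to $e_0\in A$. In either case $A\leq_T X$.

Taking $R(e,j)$ to be $f(j)=e$ gives $0'\leq_T X$. Consequently the relation ``$\Phi_e^{0'}(e)$ halts in exactly $j$ steps'' is $X$-computable. Taking it as $R$ gives $0''\leq_T X$.
\end{proof}

\begin{thm}\label{33}
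There is a computable coloring $c:\N\to 3$ such that $0''\leq_T X$ for every infinite $X$ with $\FS^{\leq 3}(X)$ monochromatic.
\end{thm}

\begin{proof}
We arrange the colors as in \cite[Section 3]{DJSW}. Take $q=7$, and let $\chi(i)$ be $0$, $1$, or $2$ according as $i\equiv\pm1$, $\pm2$, or $\pm3\pmod 7$. Then $\chi$ is a homomorphism from $(\Z/7\Z)^\times$ to $\Z/3\Z$. Let $\varepsilon(s)\in\{0,1\}$ be the parity of $N(s,C(\lambda(s),\mu(s)))$, and define
\[
c(s)=(\chi(i(s))+\varepsilon(s))\bmod 3.
\]
By (P3), this coloring detects cells, with $d=0$.

Let $X$ be infinite with $\FS^{\leq 3}(X)$ monochromatic. Suppose that three distinct elements $x,y,z\in X$ have the same values of $\lambda$ and of $i$. The first nonzero digits of $x$, $x+y$, and $x+y+z$ are then $i(x)$, $2i(x)$, and $3i(x)$ modulo $7$, and $\chi$ takes all three of its values on them. Since $c(s)$ is never congruent to $\chi(i(s))+2$, each color is avoided by one of these three sums, a contradiction. Thus $\lambda$ is finite-to-one on $X$, and Lemma \ref{coding} applies with $a=2$ and $b=3$.
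\end{proof}

\section{Two colors and sums of three lengths}\label{two}

To pass to two colors, we replace $\Z/3\Z$ by the circle $\mathbb{R}/\Z$ and use its two halves as the colors. The role of $\chi$ is played by a character given by the next lemma.

We use the Kummer--Mills theorem \cite{M} in the following form. If $r$ is an odd prime, $p_1,\dots,p_n$ are distinct primes, and $\zeta_1,\dots,\zeta_n$ are $r$th roots of unity, then for infinitely many primes $q$ some multiplicative character modulo $q$ sends each $p_h$ to $\zeta_h$.

\begin{lem}\label{character}
Let $\ell_1<\ell_2<\ell_3$ be positive integers. There are a prime $q>\ell_3$ and a homomorphism $\psi:(\Z/q\Z)^\times\to\mathbb{R}/\Z$ such that $\psi(\ell_1)$, $\psi(\ell_2)$, and $\psi(\ell_3)$ divide the circle into three arcs, each of length less than $1/2$.
\end{lem}

\begin{proof}
Choose a real $\tau$ such that $1/2<\tau\log(\ell_3/\ell_1)<1$, with this quantity so close to $1/2$ that $\tau\log(\ell_2/\ell_1)$ and $\tau\log(\ell_3/\ell_2)$ are both less than $1/2$. The three points $\tau\log\ell_h$ divide the circle as required, and so do any three points sufficiently close to them. Let $r$ be a large odd prime. For each prime $p$ dividing $\ell_1\ell_2\ell_3$, choose a multiple $\alpha_p$ of $1/r$ within $1/r$ of $\tau\log p$. The Kummer--Mills theorem provides $q>\ell_3$ and $\psi$ with $\psi(p)=\alpha_p$ for all these $p$. If $r$ is large enough, each $\psi(\ell_h)$ is sufficiently close to $\tau\log\ell_h$.
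\end{proof}

For the lengths $2,3,4$ no number theory is needed. Since $2$ is a primitive root modulo $11$ and $2^8\equiv 3$, we may take $q=11$, $\psi(2)=2/5$, $\psi(3)=1/5$, and $\psi(4)=4/5$.

\begin{thm}\label{main}
Let $L=\{\ell_1,\ell_2,\ell_3\}$, where $2\leq\ell_1<\ell_2<\ell_3$. There is a computable coloring $c:\N\to 2$ such that $0''\leq_T X$ for every infinite $X$ with $\FS^L(X)$ monochromatic.
\end{thm}

\begin{proof}
Take $q$ and $\psi$ from Lemma \ref{character}, and fix $E\in\N$ such that each of the three arcs has length less than $1/2-2/E$. This choice has the following consequence.
\begin{enumerate}
\item[(P4)] If $\theta_0\in\mathbb{R}/\Z$ and $\theta_h$ is within $1/E$ of $\theta_0+\psi(\ell_h)$ for $h=1,2,3$, then no arc of length $1/2$ contains $\theta_1$, $\theta_2$, and $\theta_3$.
\end{enumerate}
Indeed, the points $\psi(\ell_h)$ would otherwise lie in a closed arc of length $1/2+2/E$, and one of the three arcs between them would have length at least $1/2-2/E$.

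We next average the number of occupied cells over a multiplicative F{\o}lner set. For $m\geq 0$, put $M=M(m)=E(m+1)$. For $\mathbf{e}=(e_1,e_2,e_3)\in\{0,\dots,M-1\}^3$ put $k_{\mathbf{e}}=\ell_1^{e_1}\ell_2^{e_2}\ell_3^{e_3}$, so that $k_{\mathbf{e}}<q^{3M}$. Define
\[
\sigma_m(s,C)=\frac{1}{2M^3}\sum_{\mathbf{e}}N(k_{\mathbf{e}}s,C).
\]
Replacing $s$ by $\ell_h s$ removes $M^2$ terms from this sum and adds $M^2$ others. If $|C|\leq 2m$, then every term lies between $0$ and $2m$, and we obtain the following estimate.
\begin{enumerate}
\item[(P5)] If $|C|\leq 2m$, then $|\sigma_m(\ell_hs,C)-\sigma_m(s,C)|\leq m/M<1/E$.
\end{enumerate}
Now let
\[
\theta(s)=\psi(i(s))+\sigma_{\lambda(s)}\bigl(s,C(\lambda(s),\mu(s))\bigr)\pmod 1,
\]
and define
\[
c(s)=
\begin{cases}
0&\text{if }\theta(s)\in[0,1/2),\\
1&\text{if }\theta(s)\in[1/2,1).
\end{cases}
\]
The value $\theta(s)$ is a rational that can be calculated exactly, so $c$ is computable.

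The coloring detects cells, with $d(m)=3M(m)$. For under \eqref{cell}, property (P3) shows that adding $w$ to $u+t$ raises each of the $M^3$ terms by exactly $1$ and leaves $\lambda$, $i$, and $\mu$ unchanged. Thus $\theta(u+w+t)=\theta(u+t)+1/2$, and the two colors differ.

Let $X$ be infinite with $\FS^L(X)$ monochromatic. By Lemma \ref{coding}, it remains only to prove that $\lambda$ is unbounded on $X$. Assume it is not, and fix $m$ such that $\lambda(x)=m$ for infinitely many $x\in X$. Write $M=M(m)$, and let $B>m$ be an upper bound for $C(m)$. There are a number $\beta$ with $\lambda(\beta)=m$ and an infinite set $Y\subseteq X$ whose elements are all congruent to $\beta$ modulo $q^B$. If $s$ is a sum of $\ell_h$ elements of $Y$, then $s\equiv\ell_h\beta\pmod{q^B}$. Since $\ell_h<q$, it follows that
\begin{equation}\label{low}
\begin{gathered}
\lambda(s)=m,\qquad \psi(i(s))=\psi(\ell_h)+\psi(i(\beta)),\\
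\sigma_m(s,C(m))=\sigma_m(\ell_h\beta,C(m)).
\end{gathered}
\end{equation}
We shall find sums of the three lengths to which the remaining cells of $C(m,\mu(s))$ make the same contribution.

Let $R=8mM^3+2$. Choose finite intervals $I_1<\dots<I_R$ in $\N$, each of which contains, for every $h$, a sum of $\ell_h-1$ distinct elements of $Y$. This is possible because $Y$ is infinite and $\ell_1\geq 2$. Put $V=\max I_R$, and choose $J\geq B$ with $q^J>q^{3M}V$. By (P2), there is $t\in Y$ such that $t>V$ and
\[
C(m,n)\cap[1,J]=C(m)\quad\text{for all } n\geq\mu(t).
\]
For $0\leq u\leq V$ we have $t\leq t+u<2t$, and so $\mu(t+u)\in\{\mu(t),\mu(t)+1\}$.

Call an integer $u$ with $0\leq u<V$ a \emph{break} if one of the following holds.
\begin{enumerate}
\item[(i)] $\mu(t+u)\neq\mu(t+u+1)$.
\item[(ii)] For some $n\in\{\mu(t),\mu(t)+1\}$, some $\mathbf{e}$, and some cell $[j,j')$ of $C(m,n)$ with $j'>J$, exactly one of $k_{\mathbf{e}}(t+u)$ and $k_{\mathbf{e}}(t+u+1)$ occupies the cell.
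\end{enumerate}
At most one $u$ satisfies (i). In (ii), fix $n$, $\mathbf{e}$, and the cell. As a number increases, whether it occupies the cell changes only when it reaches a value congruent to $0$ or to $q^j$ modulo $q^{j'}$. As $u$ goes from $0$ to $V$, the number $k_{\mathbf{e}}(t+u)$ increases by less than $q^{j'}$ in total. So this choice of $n$, $\mathbf{e}$, and cell accounts for at most two breaks. By (P1), the number of breaks is therefore at most
\[
1+2\cdot M^3\cdot 2m\cdot 2<R.
\]

Let $I$ be one of our intervals that contains no break. For $h=1,2,3$, choose $u_h\in I$ that is a sum of $\ell_h-1$ distinct elements of $Y$, and put $s_h=t+u_h$. Since $t>V$, we have $s_h\in\FS^L(X)$. The three numbers $\mu(s_h)$ have a common value $n$. The cells $[j,j')$ of $C(m,n)$ with $j'\leq J$ are exactly the cells of $C(m)$. For each other cell and each $\mathbf{e}$, whether $k_{\mathbf{e}}s_h$ occupies the cell does not depend on $h$. By \eqref{low}, there is thus a number $\gamma$, independent of $h$, such that
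\[
\theta(s_h)=\psi(\ell_h)+\psi(i(\beta))+\sigma_m(\ell_h\beta,C(m))+\gamma.
\]
Put $\theta_0=\psi(i(\beta))+\sigma_m(\beta,C(m))+\gamma$. By (P5), $\theta(s_h)$ is within $1/E$ of $\theta_0+\psi(\ell_h)$. By (P4), the numbers $s_1$, $s_2$, and $s_3$ do not all have the same color. This contradiction finishes the proof.
\end{proof}

Taking $L=\{2,3,4\}$ gives the following.

\begin{cor}
$\HT^{\leq 4}_2$ codes $0''$. In particular, it has a computable instance with no $\Delta^0_2$ solution.
\end{cor}

\section{Sums of two lengths}\label{pairs}

Any two points lie in a closed half circle, so with only two lengths there is no room for the error allowed in (P5). We instead use a count that is exactly invariant under multiplication by the ratio of the lengths.

Fix $a<b$ in $\N$, and write $\rho=b/a=b_0/a_0$ in lowest terms. For $j\in\N$, put $n_j=2^{b+j}$ and let $Q_j$ be the odd part of $a_0^{n_j}+b_0^{n_j}$. That sum is not divisible by $4$, so $Q_j>b_0^{n_j}/2$. A prime $p$ dividing $Q_j$ divides neither $a_0$ nor $b_0$, and $b_0/a_0$ has order $2n_j$ modulo $p$. Hence $p>b$, and so $a$ and $b$ are units modulo $Q_j$. Moreover, $\rho^{n_j}\equiv-1\pmod{Q_j}$. Under multiplication by $\rho$, the orbit of a nonzero residue modulo $Q_j$ therefore has a length that divides $2n_j$ but not $n_j$. This length is $2n_j$, and in particular it is even.

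For $s\in\N$, let $h_j(s)$ be the least nonnegative residue in the orbit of $s$ modulo $Q_j$. Let $h(s)$ be the least positive integer of the form $s\rho^r$ with $r\in\Z$. We need two properties of these functions.
\begin{enumerate}
\item[(P6)] We always have $h_j(s)\leq h(s)\leq s$, and $h_j(s)=h(s)$ if $j\geq s$.
\item[(P7)] If $u\neq u'$, then only finitely many $w\in\N$ satisfy both $h(u+w)\leq u$ and $h(u'+w)\leq u'$.
\end{enumerate}
The inequalities in (P6) are immediate. For the equality, write $h_j(s)\equiv\pm s\rho^r\pmod{Q_j}$ with $|r|\leq n_j/2$. After clearing denominators, the two sides differ by at most $2sb_0^{n_j/2}$, which is less than $Q_j$ when $j\geq s$. The congruence is then an equality, necessarily with the plus sign, and so $h_j(s)\geq h(s)$.

For (P7), if $h(u+w)\leq u$, then $u+w=v\rho^r$ for some positive integers $v\leq u$ and $r$. Here $b_0^r$ divides $u+w$, and $r$ tends to infinity with $w$. If infinitely many $w$ satisfied both inequalities, then $u-u'$ would be divisible by every power of $b_0$.

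\begin{thm}\label{twolengths}
Let $1\leq a<b$ and $b\geq 3$. There is a computable coloring $c:\N\to 2$ such that $0'\leq_T X$ for every infinite $X$ with $\FS^{\{a,b\}}(X)$ monochromatic.
\end{thm}

\begin{proof}
Let $J_m=\{j\mid f(j)<m\}$. For $m\in\N$, this set has fewer than $m$ elements. For $s\in\N$, let $\nu(s)$ be the least $m\in\N$ such that $Q_m$ does not divide $s$. Since $Q_s>s$, we have $\nu(s)\leq s$. With $m=\nu(s)$, let $\iota(s)$ be the parity of an exponent $r$ such that $s\equiv h_m(s)\rho^r\pmod{Q_m}$. It is well defined because the orbit has even length. Define
\[
H(s)=\{h_j(s)\mid j\in J_{\nu(s)}\text{ and }j\leq s\},\qquad c(s)=(\iota(s)+|H(s)|)\bmod 2.
\]
This coloring is computable. Let $X$ be infinite with $\FS^{\{a,b\}}(X)$ monochromatic.

We first show that for each $m$, only finitely many $x\in X$ have $\nu(x)\leq m$. Otherwise we can find $b$ such elements that exceed every member of $J_m$ and are congruent to one another modulo each $Q_j$ with $j\leq m$ or $j\in J_m$. Let $s$ be the sum of $a$ of them and $s'$ the sum of all of them. Since $a$ and $b$ are units, $\nu(s)=\nu(s')\leq m$. Also $s'\equiv\rho s$ modulo each of these $Q_j$. Hence $H(s)=H(s')$ and $\iota(s)\neq\iota(s')$, so $c(s)\neq c(s')$, a contradiction.

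By (P7), there is at most one $u$ such that $h(u+w)\leq u$ for all but finitely many $w\in X$. Let $U$ be $\FS^{\{b-2\}}(X)$ with this number removed, if it exists. Then $U\leq_T X$, and $\nu$ is unbounded on $U$.

We claim that, given $u\in U$ and an element $j\geq u$ of $J_{\nu(u)}$, we can compute from $X$ an upper bound for $J_{\nu(u)}$. Let $m=\nu(u)$ and $p_0=j$, so that $p_0\geq m$. For $0\leq r<m$, search for $w_r\in X$ with $\nu(w_r)>p_r$ and $h(u+w_r)>u$, and put $p_{r+1}=u+w_r$. The search succeeds by the two preceding paragraphs, and $p_{r+1}>w_r>p_r$.

Suppose that $J_m$ has an element greater than $p_m$. Choose $r<m$ such that $(p_r,p_{r+1}]$ misses $J_m$, and choose distinct $w',t\in X$ with $\nu(w'),\nu(t)>\max J_m$. Then
\[
s=u+w_r+t\quad\text{and}\quad s'=u+w'+t
\]
are sums of $b$ distinct elements of $X$, and both exceed $\max J_m$. They are congruent to $u$ modulo $Q_1,\dots,Q_m$, so $\nu(s)=\nu(s')=m$ and $\iota(s)=\iota(s')$. Consider $k\in J_m$. If $k\leq p_r$, then $h_k(s)=h_k(s')=h_k(u)$. If not, then $k>p_{r+1}=u+w_r$, and (P6) gives
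\[
h_k(s)=h(u+w_r),\qquad h_k(s')=h(u)=h_j(u).
\]
The first case includes $k=j$, and the second case does occur. Hence $H(s)=H(s')\cup\{h(u+w_r)\}$. Every element of $H(s')$ is at most $u$, whereas $h(u+w_r)>u$. So $|H(s)|=|H(s')|+1$ and $c(s)\neq c(s')$. This contradiction shows that $p_m$ bounds $J_m$, as claimed.

We finish with the same two cases as in Lemma \ref{coding}. Call $u\in U$ early if $J_{\nu(u)}$ has an element $j\geq u$. If $\nu$ is unbounded on the early elements, then for a given $e$ we search for an early $u$ with $\nu(u)>e$ and apply the claim. If $\nu(u)\leq m_0$ for all early $u$, then any $u\in U$ with $\nu(u)>\max\{e,m_0\}$ is itself a bound for $J_{\nu(u)}$. Either way, $X$ decides whether $e$ is in the range of $f$.
\end{proof}

The proof applies to an arbitrary injection $f$, and it goes through in $\RCA$. The sets $J_m$ are bounded by strong $\Sigma^0_1$ bounding \cite[Exercise II.3.14]{Si}, only the finite pigeonhole principle is used, and the numbers $p_r$ are obtained by iterating a total search. Since the existence of the range of every injection is equivalent to $\ACA$ \cite[Lemma III.1.3]{Si}, we have the following.

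\begin{cor}
If $L$ is a finite set with at least two elements and $L\neq\{1,2\}$, then $\RCA\vdash\HT^L_2\rightarrow\ACA$.
\end{cor}

With four colors, two lengths are enough to reach $0''$.

\begin{cor}
If $2\leq a<b$, then $\HT^{\{a,b\}}_4$ codes $0''$.
\end{cor}

\begin{proof}
Let $q$ be a prime divisor of $Q_1$. Then $q>b$ and $\rho$ has even order modulo $q$, so there is a function $\chi:(\Z/q\Z)^\times\to 2$ with $\chi(ai)\neq\chi(bi)$ for all $i$. Working in base $q$, color $s$ by the pair consisting of $\chi(i(s))$ and the parity of $N(s,C(\lambda(s),\mu(s)))$. By (P3), this coloring detects cells. Its first coordinate prevents a solution from having $b$ elements with the same values of $\lambda$ and $i$. So $\lambda$ is unbounded on every solution, and Lemma \ref{coding} applies.
\end{proof}

\section{Open Questions}

All of our results are lower bounds. The natural counterpart to Theorem \ref{main} would say that, for every $n\geq 4$, the sets coded by $\HT^{\leq n}_2$ are exactly the sets computable from $0''$. We have neither proved nor refuted this. We also do not know whether $\HT^{\leq 3}_3$ codes $0'''$.

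Theorems \ref{33} and \ref{main} would have a common strengthening for bounded sums if $\HT^{\leq 3}_2$ coded $0''$. The hypothesis $\ell_1\geq 2$ is needed in our proof of Theorem \ref{main}, since a single element $t$ may leave a cell unoccupied that all of the sums $t+u$ under consideration occupy. Can this hypothesis be removed by using a different coloring?

Finally, we do not know whether there are two lengths $a<b$ for which $\HT^{\{a,b\}}_2$ codes $0''$. The proof of Theorem \ref{twolengths} relies on the approximation to $J_m$ being eventually correct, and the approximation to $C(m)$ need not be.

\end{document}
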